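\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\K}{\mathbb K}
\newcommand{\bA}{\mathbb A}
\newcommand{\bH}{\mathbb H}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\W}{\mathcal W}
\newcommand{\fr}{\mathfrak r}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Cone}{\operatorname{Cone}}
\newcommand{\Perf}{\operatorname{Perf}}
\newcommand{\Kos}{\operatorname{Kos}}
\newcommand{\id}{\operatorname{id}}

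\title{Homological mirror symmetry for hyperbolic orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the split-closed Fukaya category of a hyperbolic orbifold surface, of any genus and with any positive number of punctures and cone points of any orders, is equivalent to the category of matrix factorizations of a three-dimensional Landau-Ginzburg model. For spheres the mirror is an explicit quasi-projective Calabi-Yau threefold. In positive genus it is a formal Calabi-Yau threefold with at most one orbifold point.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Abouzaid, Auroux, Efimov, Katzarkov and Orlov \cite{AAEKO} identified the wrapped Fukaya category of a sphere with $n\ge3$ punctures with the category of singularities of a toric Landau-Ginzburg threefold. For smooth surfaces this half of Kontsevich's conjecture is by now well understood. Punctured surfaces of higher genus were treated by Bocklandt \cite{Bo}, Lee \cite{Lee}, Pascaleff and Sibilla \cite{PS1}, and Lekili and Polishchuk \cite{LP1}, and closed surfaces by Seidel \cite{Se2}, Efimov \cite{Ef}, and Pascaleff and Sibilla \cite{PS2}. There are also extensions to higher dimensions, such as \cite{GS,LP2}.

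A puncture can be regarded as a cone point of infinite order, and the condition $n\ge3$ says that the Euler characteristic is negative. This suggests that the theorem of \cite{AAEKO} should hold for all hyperbolic orbifolds. Much less is known in that setting. Cho, Hong and Lau \cite{CHL1} proved mirror symmetry for spheres with three cone points and non-positive Euler characteristic, and constructed noncommutative mirrors of the sphere with four cone points of order two \cite{CHL2}. Spheres with three special points, some of them punctures, occur in \cite{CCJ}. Barmeier, Schroll and Wang \cite{BSW1,BSW2} studied the $\Z$-graded Fukaya categories of surfaces with cone points of order two.

The work closest to ours in its aims is that of Bocklandt and van de Kreeke. In \cite{BK1} they describe the formal deformations of the wrapped Fukaya category by counts of orbifold polygons. In \cite{BK2} they construct a mirror functor from a formal deformation, obtained by filling in the punctures, to matrix factorizations over a noncommutative algebra. Here we construct commutative mirrors, and prove an equivalence for the Fukaya category of the orbifold itself.

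\subsection{Main results}
Let $\cC$ be an oriented orbifold surface of genus $g$, with $n\ge1$ special points $p_1,\dots,p_n$ of orders $a_j\in\{2,3,\dots,\infty\}$. The points of finite order are cone points and the others are punctures. We assume that
$$\chi(\cC)=2-2g-\sum_j(1-1/a_j)<0 .$$
If $\cC$ has a puncture, $\cF(\cC)$ denotes its wrapped Fukaya category over $\K=\C$. Otherwise $\cF(\cC)$ denotes its Fukaya category over the complex Novikov field $\K=\Lambda$. Both are $\Z/2$-graded; see Section \ref{s:fukaya}. A superscript $\pi$ denotes idempotent completion. Throughout, a monomial with an infinite exponent is zero.

\begin{theo}\label{th:sphere}
Let $g=0$, and number the special points so that $a_n\ge a_1\ge a_j$ for $1<j<n$. Let $X$ be the crepant resolution, described in Section \ref{ss:threefold}, of the hypersurface
$$uv=\prod_{j=2}^{n-1}\bigl(x-y^{a_j-1}\bigr)$$
in $\bA^4_\K$, and let
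$$W=xy+u^{a_1}+Q\,v^{a_n},$$
where $Q\in\K$ is any element transcendental over $\QQ$. Then $D^\pi\cF(\cC)$ is equivalent to $D^\pi_{sg}(W^{-1}(0))$.
\end{theo}

When all the orders are infinite we recover the main theorem of \cite{AAEKO} (see Remark \ref{rm:recover}). When $n=3$ the mirror is $\bA^3$ with the potential $uvy+u^{a_1}+y^{a_2}+Qv^{a_3}$; compare \cite{CHL1}.

\begin{theo}\label{th:genus}
Let $g\ge1$. Put $r_1=2g-1$ and $r_j=1$ for $j>1$. Let $(X,W)$ be the formal Landau-Ginzburg model of Section \ref{ss:ring}, obtained by gluing in a cycle the $n$ charts
$$\bigl([\bA^3/\mu_{r_j}],\ uvy+y^{r_ja_j}\bigr),$$
where $\mu_{r_j}$ acts with weights $(1,1,-2)$. Then $D^\pi\cF(\cC)$ is equivalent to the category of matrix factorizations $MF^\pi(X,W)$.
\end{theo}

In both cases we obtain a quasi-equivalence of $\Z/2$-graded $A_\infty$-categories with $MF^\pi(X,\lambda W)$ for some $\lambda\in\K^*$. The constant does not affect the underlying triangulated category.

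\begin{remark}
Together with \cite{Se2,Ef}, which treat $n=0$, these theorems cover all oriented hyperbolic orbifolds of finite type. We do not prove that the formal mirror in Theorem \ref{th:genus} can be replaced by a quasi-projective one, and we do not treat orbifolds with $\chi\ge0$.
\end{remark}

The proof follows Seidel's program \cite{Se1} of removing a divisor and then solving a deformation problem, with gradings used as in \cite{Se2,Sh}. We start from the theorem of Lekili and Polishchuk \cite{LP1} for $C=\cC\setminus\{p_1,\dots,p_n\}$. Hyperbolicity provides a fractional grading of $C$ in which the deformation parameter has negative degree. For this grading there is essentially only one nondegenerate deformation, so no mirror map has to be computed, and the only holomorphic curves to be counted are bigons. We then have to pass from a formal deformation, which sees only part of the wrapped category, to an equivalence at a nonzero value of the parameter. This is done with Koszul factorizations and a connectedness argument in the spirit of automatic generation \cite{Ga2}.

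Section \ref{s:alg} collects algebraic preliminaries, and Section \ref{s:class} proves the uniqueness of the deformation. Section \ref{s:fukaya} shows that the Fukaya category of $\cC$ arises from it. The mirrors are constructed in Section \ref{s:LG}. Section \ref{s:B} proves Theorem \ref{th:genus}, as well as a version of Theorem \ref{th:sphere} with a toric mirror of higher dimension, from which Theorem \ref{th:sphere} is deduced in Section \ref{s:three}. The appendix constructs the curves needed when $\cC$ is closed.

\section{Graded deformations}\label{s:alg}

In this section and the next the ground field is $\C$. A \emph{graded category} is an $A_\infty$-category whose morphisms have both a parity in $\Z/2$ and a degree in $\QQ$, such that $m_k$ has parity $k$ and degree $2-k$ (compare \cite[Section 7]{AAEKO}). Objects may be shifted independently in parity and degree. We write $HH^{ev,d}$ and $HH^{odd,d}$ for the homogeneous parts of Hochschild cohomology.

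Fix a rational number $\delta>0$ and an even variable $q$ of degree $-\delta$. For a graded complex $V$, let $V[[q]]$ be the graded completion of $V[q]$; its part of degree $d$ is $\prod_m q^mV^{d+m\delta}$. If the cohomology of $V$ is bounded above, then $V[q]\to V[[q]]$ is a quasi-isomorphism.

A \emph{deformation} of a graded category $\cA$ is a Maurer-Cartan element $\alpha=\sum_{m\ge1}q^m\alpha_m$, where $\alpha_m$ is an even Hochschild cochain of degree $2+m\delta$. Curvature is allowed. The \emph{first order class} is $[\alpha_1]\in HH^{ev,2+\delta}(\cA)$. Two deformations are \emph{equivalent} if they are related by a gauge transformation $\exp(\sum_{m\ge1} q^m\beta_m)$, with $\beta_m$ odd of degree $1+m\delta$. We use the following standard facts (see for instance \cite{LV}).
\begin{itemize}
\item[(D1)] Deformations can be pulled back along fully faithful functors. An equivalence between an uncurved deformation and such a pullback gives an $A_\infty$-functor over $\C[[q]]$, in which each image object carries a bounding cochain divisible by $q$. It is a quasi-isomorphism on completed morphism complexes.
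\item[(D2)] If $\alpha\equiv\alpha'$ modulo $q^m$, then $\alpha_m-\alpha'_m$ is a cocycle. If it is exact, a gauge transformation of order $q^m$ makes $\alpha\equiv\alpha'$ modulo $q^{m+1}$.
\item[(D3)] If $\zeta$ is a cocycle and $m\ge2$, then $\exp(q^{m-1}\zeta)$ changes $\alpha_m$ by $\pm[\zeta,\alpha_1]$ and leaves the lower terms unchanged.
\end{itemize}

The curves in an orbifold do not generate the wrapped category of the complement of the cone points. The next lemma shows that they can nevertheless have the same deformation theory.

\begin{lemma}\label{l:torsion}
Let $\cT$ be a triangulated graded category, and $F$ an even Hochschild class of positive degree which annihilates all classes of sufficiently negative degree. Let $\cA\subset\cT$ be a full subcategory which split-generates the same subcategory as the objects $\Cone(F_E)$, $E\in\cT$. Then $HH(\cT)\to HH(\cA)$ is an isomorphism in each degree.
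\end{lemma}

\begin{proof}
Regard $F$ as an endomorphism of the diagonal bimodule $\Delta$. Let $\Delta[F^{-1}]$ be its telescope, and let $\Delta_F$ be the fiber of $\Delta\to\Delta[F^{-1}]$. The bimodule $\Delta_F$ is a colimit of shifted cones of powers of $F$, so tensoring with it takes values in the localizing subcategory generated by $\cA$. Tensoring with $\Delta[F^{-1}]$ takes values in the right orthogonal of $\cA$, since $F$ is nilpotent on objects of $\cA$. Hence $\Delta_F\simeq\cT\otimes_\cA\cT$ and $HH(\cA)=\Hom(\Delta_F,\Delta)$.

In degree $d$, the complex $\hom(\Delta[F^{-1}],\Delta)$ is the homotopy limit of a tower whose cohomology consists of the groups $HH^{d-N\deg F}(\cT)$, with transition maps $F$. All but finitely many of these maps vanish, so the limit is acyclic.
\end{proof}

\section{A classification of deformations}\label{s:class}

Let $S$ be a surface with punctures $p_1,\dots,p_n$ and $\chi(S)<0$. We shall take $S$ to be $C$ or a finite cover of $C$. A trivialization of a power of $TS$ makes the wrapped Fukaya category a graded category. We denote by $\W(S)$ the category of twisted complexes of arcs. The gradings form a torsor over $H^1(S;\QQ)$. If $\xi_j$ is the degree of a Reeb chord making one full turn at $p_j$, then
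\begin{equation}\label{eq:sum}
\xi_1+\dots+\xi_n=-2\chi(S),
\end{equation}
and every rational solution of \eqref{eq:sum} occurs.

Assign orders $a_j\in\{1,2,\dots,\infty\}$ to the punctures, not all infinite, and suppose that the grading satisfies
\begin{equation}\label{eq:grading}
a_j\xi_j=2+\delta\quad(a_j<\infty),\qquad \xi_j<0\quad(a_j=\infty).
\end{equation}
For $S=C$ such a grading exists. If $\cC$ is closed, \eqref{eq:sum} becomes $\delta\sum 1/a_j=-2\chi(\cC)$, which has a positive solution because $\cC$ is hyperbolic. If $\cC$ has punctures, we take $\delta$ large and give all the $\xi_j$ with $a_j=\infty$ the same value. We fix this grading of $C$ from now on.

\begin{lemma}\label{l:HH}
The category $\W(S)$ is homologically smooth, and its Hochschild cohomology has the following properties.
\begin{itemize}
\item[(1)] $HH^{ev}$ has a basis consisting of $1$ and the powers $x_j^l$, $l\ge1$, of classes $x_j$ of degree $\xi_j$. The class $x_j$ acts on an embedded arc by the sum of the full turns at its ends at $p_j$. The space $HH^{odd}$ is spanned by $H^1(S)$, in degree $1$, and by one class of degree $l\xi_j+1$ for each $j$ and $l\ge1$.
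\item[(2)] If $i\ne j$, then $x_i$ annihilates the classes attached to $p_j$.
\item[(3)] For each $j$ and $l\ge1$ there is an odd class $\zeta_{j,l}$ of degree $l\xi_j+1$ such that $[\zeta_{j,l},x_j^m]=m\,x_j^{m+l}$ and $[\zeta_{j,l},x_i^m]=0$ for $i\ne j$.
\end{itemize}
\end{lemma}

\begin{proof}
The wrapped category of a Weinstein manifold is smooth, and the closed-open map from symplectic cohomology to its Hochschild cohomology is an isomorphism \cite{Ga1,CDGG}. The symplectic cohomology of $S$ is the sum of $H^*(S)$ and one copy of $H^*(S^1)$ for each multiple of each boundary circle. This gives (1). See \cite{BK1} for a direct calculation.

This basis is homogeneous for all gradings at once. By \eqref{eq:sum}, the $\xi_j$ are linearly independent as functions of the grading. For $i\ne j$ and $l\ge 1$, the function $\xi_i+l\xi_j$ is therefore not a multiple of any $\xi_k$. This proves (2).

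For (3), suppose first that $n\ge2$. If $[x_j^l,x_i^m]\neq0$, then $l\xi_j+m\xi_i-l'\xi_k=2$ for all gradings, for some $k$ and some $l'\ge0$. By \eqref{eq:sum} this forces $\chi(S)=-1$, so that $n=3$, and forces the left side to equal $\xi_1+\xi_2+\xi_3$. This is impossible, so these brackets vanish. Let $e$ be the Euler derivation of a class in $H^1(S;\QQ)$ for which $x_j$ has weight one. By the Leibniz rule and (2), we may take $\zeta_{j,l}=x_j^l\,e$.

If $n=1$, then $S$ has a connected double cover with two punctures. Invariant Hochschild cochains on the cover descend to $S$, compatibly with brackets. We take the sum of a class $\zeta_{1,l}$ on the cover and its translate.
\end{proof}

Put $F_S=\sum_{a_j<\infty}x_j^{a_j}$. Call an object \emph{torsion} if $F_S$ acts nilpotently on it. The torsion objects are split-generated by the cones of $F_S$ on a generating set of arcs. We say that $\cA$ \emph{generates the torsion} if it consists of torsion objects and split-generates all of them. In that case $HH(\cA)=HH(\W(S))$ in each degree, by Lemmas \ref{l:torsion} and \ref{l:HH}(2). By \eqref{eq:grading}, the first order class of a deformation of $\cA$ or of $\W(S)$ then has the form $\sum_{a_j<\infty}c_jx_j^{a_j}$. We call the deformation \emph{nondegenerate} if every $c_j$ is nonzero.

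\begin{prop}\label{p:class}
Suppose that $\cA\subset\W(S)$ generates the torsion. Let $\alpha$ and $\alpha'$ be nondegenerate deformations of $\cA$ and $\W(S)$ respectively. After changing $\alpha'$ by an automorphism of $\W(S)$ and a rescaling of $q$, its restriction to $\cA$ is equivalent to $\alpha$.
\end{prop}

\begin{proof}
The group $H^1(S;\C^*)$ acts on $\W(S)$, and multiplies the $x_j$ by arbitrary scalars with product one. Rescaling $q$ multiplies all the $c_j$ by a common scalar. We can therefore make the first order classes equal, and by (D2) we may assume that $\alpha\equiv\alpha'$ modulo $q^2$.

Suppose that $\alpha\equiv\alpha'$ modulo $q^m$, with $m\ge2$. The class of $\alpha_m-\alpha'_m$ is a combination of the $x_j^l$ with $l\xi_j=2+m\delta$. By \eqref{eq:grading}, this equation implies that $a_j<\infty$ and $l>a_j$. For such $j$ and $l$, the class $\zeta_{j,l-a_j}$ has degree $1+(m-1)\delta$, and its bracket with the first order class is $a_jc_jx_j^l$. By (D3) and (D2) we can make $\alpha\equiv\alpha'$ modulo $q^{m+1}$. The product of these gauge transformations converges $q$-adically.
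\end{proof}

\section{The Fukaya category of $\cC$}\label{s:fukaya}

Write $\cC=\bH/\Gamma$, where $\bH$ is the hyperbolic plane, and equip $\cC$ with an area form, cylindrical at the punctures. Choose a finite Galois cover $\Sigma\to\cC$ by a smooth surface, with group $G$. If $\Sigma$ has punctures, let $\cF(\Sigma)$ be its wrapped Fukaya category. If $\Sigma$ is closed, let $\cF(\Sigma)$ be the Fukaya category of \cite{AS}, whose objects are immersed curves that lift to embedded lines in $\bH$, equipped with spin structures and unitary local systems. After taking copies of the objects on which $G$ acts freely, the perturbation data can be chosen equivariantly, and then $G$ acts strictly. We set
$$\cF(\cC)=\cF(\Sigma)\rtimes G .$$

The morphisms of this category are generated by intersections and chords between the images of the curves in $\cC$, and its operations count polygons in $\bH$. Arcs lift to every cover, and a closed curve is a summand of each of its multiple covers. Hence $D^\pi\cF(\cC)$ does not depend on $\Sigma$, and we may enlarge $\Sigma$ when convenient. In the same way, if $D\subset\Sigma$ is the preimage of the cone points and $\Sigma^\circ=\Sigma\setminus D$, then $\W(\Sigma^\circ)\rtimes G$ and $\W(C)$ have the same split closure.

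For a closed surface of genus $h\ge2$ we use two facts from \cite[Section 2]{AS}. An $A_{2h}$-chain of simple closed curves split-generates the Fukaya category. Two objects related by a regular homotopy through unobstructed curves, which sweeps zero area, are isomorphic. The chain may be taken to be balanced, so \cite{Se2,Ef} identify the category with equivariant matrix factorizations of an isolated singularity, which is smooth \cite{Dy}. Crossed products by finite groups preserve smoothness in characteristic zero. Thus $\cF(\cC)$ is homologically smooth in all cases.

The aim of this section is the following statement.

\begin{theo}\label{th:A}
Suppose that $\cC$ has a cone point. There is an uncurved graded category $\cA_q$ over $\C[q]$, with free morphism spaces which are bounded above, such that:
\begin{itemize}
\item[(1)] $\cA_0$ is a full subcategory of $\W(C)$ which generates the torsion;
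\item[(2)] for some $q_0\in\K^*$, the specialization of $\cA_q$ at $q=q_0$ is a split-generating full subcategory of $D^\pi\cF(\cC)$;
\item[(3)] $\cA_q$ is a nondegenerate deformation of $\cA_0$.
\end{itemize}
\end{theo}

Pull back the grading of $C$ to $\Sigma^\circ$. It satisfies \eqref{eq:grading}, with order $1$ at the points of $D$. We choose a $G$-invariant collection of objects in $\Sigma^\circ$ as follows.

If $\cC$ has punctures, we take the embedded arcs whose ends run to punctures of $\Sigma$.

If $\cC$ is closed, choose a primitive $\theta$ of the area form on $C$ whose lift to $\bH$ has the same residue at all preimages of cone points. The area of a polygon $\phi$ in $\Sigma$ is then
\begin{equation}\label{eq:area}
\int_{\partial\phi}\theta+\varepsilon\,(\phi\cdot D),
\end{equation}
for a constant $\varepsilon>0$. Call a closed curve \emph{good} if it is $\theta$-exact, has Maslov class zero for our grading, and lifts to an embedded line in $\bH$. We take the finite collection of good simple closed curves given by Proposition \ref{p:curves}, with all rank one local systems over $\C$.

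Using perturbations which are trivial near $D$, count each polygon $\phi$ with weight $q^{\phi\cdot D}$. This defines the relative Fukaya category $\tilde\cA_q$ of \cite{Se1}. It has no curvature, since the objects bound no discs in $\Sigma$. A full turn at a point of $D$ has degree $2+\delta$, whereas it would have degree $2$ for a grading which extends over that point. The index formula therefore shows that $\tilde\cA_q$ is graded, with $\deg q=-\delta$. In particular the corners of a rigid polygon determine $\phi\cdot D$, so the counts are finite. The Floer complexes are bounded above, because each additional turn at a puncture of $\Sigma$ lowers the degree.

We set $\cA_q=\tilde\cA_q\rtimes G$. Replacing each object $A$ by $A\oplus A[1]$, we may assume that $\cA_0$ lies in $\W(C)$ and not merely in its split closure.

\begin{proof}[Proof of Theorem \ref{th:A}]
(1) Setting $q=0$ retains the polygons in $\Sigma^\circ$, so $\tilde\cA_0$ is a full subcategory of the wrapped category of $\Sigma^\circ$. Its objects are torsion, since their endomorphisms are bounded above. It suffices to show that they generate the torsion there. In the closed case this is Proposition \ref{p:curves}(1).

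In the punctured case, $\W(\Sigma^\circ)$ is generated by arcs $L$ with at least one end at a puncture of $\Sigma$. If both ends are at such punctures, then $L\in\tilde\cA_0$. If one end is at $p\in D$, then $F_{\Sigma^\circ}$ acts on $L$ by $x_p$. The cone of this chord is the arc which follows $L$, goes around $p$ and returns \cite{HKK,GPS}. This arc belongs to $\tilde\cA_0$.

(2) In the punctured case take $q_0=1$; the arcs generate $\cF(\Sigma)$. In the closed case take $q_0=T^\varepsilon$, where $T$ is the Novikov variable. By \eqref{eq:area}, rescaling the generators by their actions turns our weights into the area weights. Generation is Proposition \ref{p:curves}(2).

(3) The first order class of $\tilde\cA_q$ is $\sum_{p\in D}c_px_p$, with $c_p$ constant on $G$-orbits. Comparing actions on arcs, we see that the first order class of $\cA_q$ is $\sum c_jx_j^{a_j}$, with the same coefficients. Fix $p\in D$. We claim that there are objects $\gamma,\gamma'$ of $\tilde\cA_q$, cocycles $s:\gamma\to\gamma'$ and $s':\gamma'\to\gamma$ with
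\begin{equation}\label{eq:bigon}
[s'][s]=\pm q\cdot\id_\gamma,
\end{equation}
and an embedded arc $L$, from $p$ to another point of $Gp$, which crosses $\gamma$ once and misses $\gamma'$.

In the punctured case, enlarge $\Sigma$ so that $|Gp|\ge2$. Take parallel nonseparating arcs $\gamma,\gamma'$ such that the strip between them contains $p$ and no other point of $D$. The arc $L$ exists because the complement of the strip is connected. In the closed case take the configuration of Proposition \ref{p:curves}(3), with the brane structure on $\gamma'$ transported from $\gamma$. In both cases $s$ and $s'$ are the usual generators giving an isomorphism between $\gamma$ and $\gamma'$ in $\cF(\Sigma)$. Their product counts one bigon, which meets $D$ once. This gives \eqref{eq:bigon}.

Suppose that $c_p=0$. By Lemma \ref{l:torsion}, $\tilde\cA_q/q^2$ extends to a first order deformation of the wrapped category of $\Sigma^\circ$. By Lemma \ref{l:HH}(1) the curvature of $L$ is exact, so it can be removed. The deformed Floer cohomology of $L$ with $\gamma$ is then $\C[q]/q^2$, and that of $L$ with $\gamma'$ is zero. But by \eqref{eq:bigon}, multiplication by $q$ on the first group factors through the second. This is a contradiction.
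\end{proof}

\section{The Landau-Ginzburg mirrors}\label{s:LG}

\subsection{The threefold in genus zero}\label{ss:threefold}
For $2\le j\le n-1$, take a copy of $\bA^3$ with coordinates $(u_j,v_j,y)$, and put $x=u_jv_j+y^{a_j-1}$ on it. The open sets $\{v_j\neq0\}$ and $\{u_{j+1}\ne0\}$ are copies of $\Gm\times\bA^2$, with coordinates $(v_j,x,y)$ and $(u_{j+1},x,y)$. We glue them by $u_{j+1}=v_j^{-1}$, and call the result $X$. With $V_i=x-y^{a_i-1}$, the formulas
\begin{equation}\label{eq:uv}
u=u_j\prod_{i<j}V_i,\qquad v=v_j\prod_{i>j}V_i
\end{equation}
define global functions. The threefold $X$ is a base change of the standard projective small resolution of $uv=V_2\cdots V_{n-1}$, so it is quasi-projective. The forms $du_j\,dv_j\,dy$ trivialize its canonical bundle.

\subsection{Toric models in genus zero}\label{ss:toric}
In general the threefold above has no grading compatible with \eqref{eq:grading}, so we first work with toric models. Partition $\{2,\dots,n-1\}$ into blocks on each of which $a_j$ is constant. We write $b(j)$ for the block of $j$, and $k_b$, $a_b$, $\xi_b$ for the size of a block $b$ and the common values of $a_j$ and $\xi_j$ on it.

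Let $Y$ be the smooth toric variety whose $j$-th chart has coordinates $u_j$, $v_j$ and $V_b$ for $b\ne b(j)$, with $V_{b(j)}=u_jv_j$ and $u_{j+1}=v_j^{-1}$. Define $u$ and $v$ by \eqref{eq:uv}, reading $V_i$ as $V_{b(i)}$. Let $X^{tor}$ be the product of $Y$ with an affine space with one coordinate $U_b$ for each block, and put
$$W_0=\sum_bU_bV_b,\qquad F=u^{a_1}+\sum_bU_b^{a_b}+v^{a_n}.$$
The variety $X^{tor}$ is Calabi-Yau. When the blocks are singletons, $(X^{tor},W_0)$ is the mirror of $C$ used in \cite{LP2}.

The locus $Z_0=\{V_b=0\text{ for all }b\}\subset Y$ is a nodal chain of rational curves with an affine line at each end. The critical locus of $W_0$ is the union of $Z_0$ and one further affine line through each node. We call these $n$ affine lines the \emph{legs}. We call $u$, $U_b$, $v$ the \emph{leg functions}, and denote them by $h_i$ and their orders by $a_i$. Set $\deg u=\xi_1$, $\deg U_b=\xi_b$ and $\deg V_b=2-\xi_b$. Then $\deg v=\xi_n$ by \eqref{eq:sum}.

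\subsection{Positive genus}\label{ss:ring}
For $j\in\Z/n$, let $X_j=[\bA^3/\mu_{r_j}]$ be as in Theorem \ref{th:genus}, with coordinates $(u_j,v_j,y_j)$. The $j$-th leg is the $y_j$-axis. The leg function $h_j$ equals $y_j^{r_j}$ on $X_j$ and is zero on the other charts. Let $W_0=u_jv_jy_j$ on $X_j$, and let $F=\sum h_j^{a_j}$. On $X_j$ we have
$$W_0+qF=\tilde x_jy_j,\qquad \tilde x_j=u_jv_j+q\,y_j^{r_ja_j-1}.$$
The open sets $\{v_j\ne0\}$ and $\{u_j\ne0\}$ are identified with $(\Gm\times\bA^2,\,xy)$ by the invariant coordinates
$$(z,x,y)=(v_j^{r_j},\ \tilde x_jv_j^{-2},\ y_jv_j^2)\quad\text{and}\quad(z,x,y)=(u_j^{-r_j},\ \tilde x_ju_j^{-2},\ y_ju_j^2).$$
For a given value of $q$, complete each $X_j$ along the singular locus of the zero fiber. The two open sets then become disjoint. Gluing $\{v_j\ne0\}$ to $\{u_{j+1}\ne0\}$ by these coordinates gives a smooth formal Deligne-Mumford stack with a potential. The forms $r_j\,du_j\,dv_j\,dy_j$ glue to a volume form. The model $(X,W)$ of Theorem \ref{th:genus} is the one with $q=1$.

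Let $Z_0$ be the cycle of stacky rational curves obtained by gluing the loci $\{y_j=u_jv_j=0\}$. Since $\sum2r_j=-2\chi(C)$, we can choose degrees $\omega_j$ for the coordinates $v_j^{r_j}=u_{j+1}^{-r_{j+1}}$ so that $\xi_j=2r_j+\omega_{j-1}-\omega_j$. Requiring $\deg W_0=2$ then gives $\deg h_j=\xi_j$.

\begin{remark}\label{rm:scale}
In Sections \ref{ss:toric} and \ref{ss:ring}, $W_0$ has degree $2$ and $F$ has degree $2+\delta$. Rescaling the coordinates according to their degrees thus turns $W_0+qF$, for any $q\in\K^*$, into a constant multiple of $W_0+F$. In the toric models the same holds if the monomials of $F$ are given arbitrary nonzero coefficients. Indeed, the subtorus preserving $W_0$ rescales the leg functions subject only to the invariance of $uv\prod U_b^{k_b}$, so it can make these coefficients equal.
\end{remark}

\section{The category of D-branes of type B}\label{s:B}

In this section we work with any one of the models of Sections \ref{ss:toric} and \ref{ss:ring}, and we omit the total space from the notation. The category $MF^\pi$ is the category of global sections of the sheaf of idempotent complete categories of matrix factorizations. On a smooth quasi-projective variety it agrees with $D^\pi_{sg}$ of the zero fiber \cite{Or1,Pr}. It is unchanged by completion along the singular locus of that fiber \cite{Or2}.

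\begin{theo}\label{th:B}
For some $q\in\K^*$, there is a quasi-equivalence between $D^\pi\cF(\cC)$ and $MF^\pi(W_0+qF)$.
\end{theo}

By Remark \ref{rm:scale}, this implies Theorem \ref{th:genus}.

\subsection{A dg model}
Consider collections $P=(P_j)$ of finite rank free $\Z/2$-graded modules on the charts, equivariant on the orbifold chart. In genus zero, let $\rho^+P_j$ and $\rho^-P_{j+1}$ be the restrictions to the overlap of two consecutive charts. In positive genus, put
$$\rho^+P_j=\bigl((P_j/y_jP_j)[v_j^{-1}]\bigr)^{\mu_{r_j}},\qquad \rho^-P_j=\bigl((P_j/y_jP_j)[u_j^{-1}]\bigr)^{\mu_{r_j}},$$
regarded as modules over Laurent polynomials in $z$. On matrix factorizations, these are restriction to the overlap followed by Kn\"orrer's equivalence; their values are homotopy equivalent to complexes of finite rank. Define
$$\hom(P,P')=\bigoplus_j\Hom(P_j,P_j')\ \oplus\ \bigoplus_j\Hom(\rho^+P_j,\rho^-P'_{j+1})[-1],$$
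where the product of two elements of the second sum is zero.

A \emph{factorization} of $W=W_0+qF$ is a collection $P$ with an odd element $\mathsf d=(d_j,\varphi_j)\in\hom(P,P)$, such that $\mathsf d^2=W$ and the $\varphi_j$ are homotopy equivalences. This is the usual model for a homotopy limit. Over $\K$, the factorizations therefore form a full subcategory of $MF^\pi(W)$.

The point of this model is that the spaces $\hom(P,P')$ do not depend on $q$, and that $W_0$ and the $h_i$ are central in them. Hence the curvature $qF$ defines a deformation, in the sense of Section \ref{s:alg}, of the category of graded factorizations of $W_0$ over $\C$. An object with a bounding cochain for this deformation is a graded factorization of $W_0+qF$ over $\C[[q]]$.

\begin{prop}\label{p:base}
There is a fully faithful graded functor from $\W(C)$ to the graded factorizations of $W_0$.
\end{prop}

\begin{proof}
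Let $\deg_0$ be the $\Z$-grading in which the $U_b$, or the $y_j$, have degree $2$ and the other coordinates have degree $0$. Call $\deg-\deg_0$ the weight. By the form of Kn\"orrer periodicity proved in \cite{Is,Hi}, and by descent, the factorizations of $W_0$ graded by both $\deg_0$ and weight form the bounded derived category of weight-graded coherent sheaves on $Z_0$.

In the notation of \cite{LP1}, the curve $Z_0$ is the chain $C(0,1,\dots,1,0)$ or the ring $R(2g-1,(1)^{n-1};1)$. Theorem B of that paper identifies $D^b\mathrm{Coh}(Z_0)$ with the wrapped Fukaya category of $C$, for a certain $\Z$-grading. Its proof presents both categories as the same quotient of the derived category of a quiver algebra with monomial relations, concentrated in degree zero. The arrows are monomial maps between torus-equivariant objects on one side and boundary chords on the other, and the quiver is a deformation retract of $C$.

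The weights of the arrows thus define a class in $H^1(C;\QQ)$, and the equivalence respects the resulting weight gradings. Adding weight to degree changes the grading of $C$ by this class. Reading off the arrows around a boundary component shows that its full turn has the same degree and weight as the coordinate on the corresponding leg. So the new grading has the prescribed values $\xi_j$.
\end{proof}

Sections \ref{s:class} and \ref{s:fukaya} use only the values $\xi_j$, so we take the grading of $C$ to be the one just obtained. Let $\cT$ be the essential image of $\W(C)$.

\begin{lemma}\label{l:nil}
When $q$ is invertible, each leg function of finite order acts nilpotently, up to homotopy, on every factorization of $W=W_0+qF$. The singular locus $Z$ of $W^{-1}(0)$ is the union of the compact part of $Z_0$ and the legs of infinite order.
\end{lemma}

\begin{proof}
The function $W$ is null-homotopic, since $[\mathsf d,\mathsf d]=2W$. Let $\partial$ be a global vector field in genus zero, or in positive genus an invariant vector field on one chart which is divisible by $y_j$. Then $\partial W$ is null-homotopic too: a homotopy is $[\nabla,\mathsf d]$, where $\nabla$ lifts $\partial$ to the free modules $P_j$.

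In positive genus, the field $h_j(y_j\partial_{y_j}-u_j\partial_{u_j})$ gives $qh_j^{a_j+1}\simeq0$. In genus zero, the toric vector fields give
$$\tau:=qa_1u^{a_1}\simeq qa_nv^{a_n},\qquad qa_bU_b^{a_b}\simeq-U_bV_b\simeq k_b\tau,$$
where terms of infinite order are zero. If some order is infinite, then $\tau\simeq0$. Otherwise $0\simeq W\simeq\chi(\cC)\,\tau$, so again $\tau\simeq0$. This proves the first claim.

The same identities show that the leg functions of finite order vanish on $Z$. Since $a_i\ge2$, the differential $dF$ vanishes wherever they all do. So $Z$ is their common zero set in the critical locus of $W_0$.
\end{proof}

The set $Z$ is connected; its compact part is a single point when $g=0$ and $n=3$. Let $t$ be the sum of the leg functions of infinite order. The map $t:Z\to\bA^1$ is proper.

\subsection{Specializing the parameter}
Suppose that $\cC$ has a cone point, so that $t$ is zero or has negative degree. Let $\cB$ be the category of graded factorizations of $W_0+qF$ over $\C[[q]]$ whose reduction modulo $q$ lies in $\cT$. A power series cannot be evaluated at $q\ne0$, so we look for generators of $\cB$ which are polynomial in $q$.

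Write $(f,f')$ for the rank one factorization of $ff'$. With tensor products taken over the leg functions of finite order, put
$$K^\pm=\bigotimes_i\,(h_i,\ \pm q\,h_i^{a_i-1}),\qquad \Kos=\bigotimes_i\,(h_i,0).$$
Then $K^\pm$ is a factorization of $\pm qF$, and $K^-$ is dual to $K^+$ up to a shift. We claim that
\begin{equation}\label{eq:KK}
K^+\otimes K^-\ \text{is a direct sum of shifts of}\ \Kos .
\end{equation}
Indeed, for a single function $h$ of order $a$, the tensor product is an exterior algebra on $\theta_1,\theta_2$ with differential $h(\theta_1+\theta_2)+qh^{a-1}(\partial_1-\partial_2)$. After a linear change of variables this is $h\theta_1+qh^{a-1}\partial_2$. Since $a\ge2$, it is conjugate to $h\theta_1$ by $\exp(qh^{a-2}\partial_1\partial_2)$.

For $E,E'\in\cT$, the object $\Kos\otimes E'$ is supported on $Z$. Therefore
\begin{equation}\label{eq:fg}
\Hom(E,\Kos\otimes E')\ \text{is finitely generated over}\ \C[t],
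\end{equation}
and in particular it is bounded above.

\begin{lemma}\label{l:nondeg}
The deformation of $\cT\simeq\W(C)$ defined by $qF$ is nondegenerate.
\end{lemma}

\begin{proof}
Write its class as $\sum c_jx_j^{a_j}$. Suppose that $c_j=0$, and let $L$ be an essential arc ending at $p_j$. All powers of $x_j$ survive in the cokernel of $F$ on $\End(L)$, so $\Hom(L,\Cone(F_L))$ is unbounded above. On the other hand $\Cone(F_L)$ is supported on $Z$, so this space is bounded above, as in \eqref{eq:fg}.
\end{proof}

Let $\cG$ be the graded dg category over $\C[q]$ with objects $K^+\otimes E$, $E\in\cT$, and with morphisms polynomial in $q$.

\begin{lemma}\label{l:algebraize}
The completion functor $\cG\to\cB$ is fully faithful, and its image split-generates $\cB[q^{-1}]$.
\end{lemma}

\begin{proof}
By \eqref{eq:KK}, $\hom_\cG(K^+\otimes E,K^+\otimes E')$ is a finite sum of shifts of $\hom(E,\Kos\otimes E')[q]$. By \eqref{eq:fg}, completing it does not change its cohomology.

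Let $M\in\cB$, with reduction $M_0$, and put $M'=K^-\otimes M$. This is a factorization of $W_0$ over $\C[[q]]$. We first show that it is split-generated by the constant objects $E\in\cT$. Consider the $\cT[q]$-module $N=\hom(-,M')$. The complex $N(E)$ is $q$-adically complete, and its reduction is $\hom(E,\Kos\otimes M_0)$. By \eqref{eq:fg}, the cohomology of $N(E)$ is bounded above. By the graded Nakayama lemma it is finitely generated over $\C[t,q]$. So $N(E)$ is perfect over $\C[t,q]$.

The category $\cT$ is smooth over $\C$. If $t\neq0$ it is also smooth over $\C[t]$, because base change along $\C[t]\otimes\C[t]\to\C[t]$ takes the diagonal bimodule $\Delta$ to the sum of $\Delta$ and a shift of $\Delta$. Over a smooth category, a module with perfect values is perfect. Hence $N$ is represented by an object of $\Perf\cT[q]$. The completion of this object maps to $M'$. The map is an isomorphism modulo $q$, and so it is an isomorphism.

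It follows that $K^+\otimes M'$ is split-generated by $\cG$. By \eqref{eq:KK}, so is $\Kos\otimes M$. If a function $h$ is nilpotent on an object, then that object is a summand of the cone of a power of $h$, and hence is split-generated by the cone of $h$. By Lemma \ref{l:nil}, applied to the $h_i$ in turn, $M$ is split-generated by $\Kos\otimes M$ once $q$ is inverted.
\end{proof}

\begin{prop}\label{p:ff}
For some $q\in\K^*$, there is a fully faithful $A_\infty$-functor $D^\pi\cF(\cC)\to MF^\pi(W_0+qF)$.
\end{prop}

\begin{proof}
If there are no cone points, then $F=0$, and we forget the grading in Proposition \ref{p:base}, whose proof does not use \eqref{eq:grading}.

Otherwise, Theorem \ref{th:A} and Lemma \ref{l:nondeg} allow us to apply Proposition \ref{p:class}. The morphism spaces of $\cA_q$ are bounded above, hence already complete. After rescaling $q$, (D1) therefore gives a fully faithful functor $\cA_q\to\cB$. By Lemma \ref{l:algebraize} we obtain a fully faithful functor
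$$\cA_q[q^{-1}]\longrightarrow\Perf\cG[q^{-1}]$$
over the graded field $\C[q^{\pm1}]$. Now specialize $q$ to the value in Theorem \ref{th:A}(2), and forget the degrees. The source becomes a split-generating subcategory of $D^\pi\cF(\cC)$, and $\cG$ becomes a full subcategory of $MF^\pi(W_0+qF)$.
\end{proof}

\subsection{Generation}
The following lemma completes the proof of Theorem \ref{th:B}.

\begin{lemma}
The functor of Proposition \ref{p:ff} is essentially surjective.
\end{lemma}

\begin{proof}
Let $\cF$ be its image, $A$ a split-generator of $\cF$, and $Z'\subset Z$ the support of $A$. The total space is Calabi-Yau. By Serre duality (see \cite{AJL} for formal schemes), $\Hom(E,E')$ and $\Hom(E',E)$ are therefore finite dimensional and dual up to a shift whenever one of the two objects has proper support.

\emph{Step 1.} Let $E$ have proper support. Since $\cF$ is smooth, the module $\Hom(-,E)$ over $\cF$ is represented by some $E'\in\cF$. The cone $E''$ of $E'\to E$ is right orthogonal to $\cF$. The algebra $\End(E')=\Hom(E',E)$ is finite dimensional, so $E'$ has proper support, and hence so does $E''$. By duality $E''$ is also left orthogonal to $\cF$. Thus $E=E'\oplus E''$.

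\emph{Step 2.} For a closed point $z\in Z$, let $k_z$ be the sum of the simple sheaves at $z$. An object is orthogonal to $k_z$ exactly when its support misses $z$. The algebra $\End(k_z)$ is the Clifford algebra of the Hessian \cite{Dy}, or at the orbifold point the crossed product of an exterior algebra by a faithful action of $\mu_{2g-1}$. It has no nontrivial even central idempotent. By Step 1, it follows that $k_z\in\cF$ for all $z\in Z'$. Consequently, in Step 1 the support of $E'$ lies in $Z'$ and the support of $E''$ misses $Z'$. Applying this to the structure sheaf of a compact irreducible component of $Z$, we see that the component is either contained in $Z'$ or disjoint from it.

\emph{Step 3.} Suppose that $\cC$ has $m>0$ punctures, so that $Z$ has $m$ legs. The determinant of the Hessian transverse to a leg is a homogeneous polynomial in $q$ and the coordinate of the leg. It is nonzero at $q=0$, and hence, by homogeneity, at every value of $q$. The category at the generic point of a leg is therefore that of modules over a nondegenerate Clifford algebra. It follows that $\End(A)\otimes_{\K[t]}\K(t)$ is a product of graded simple algebras, one for each leg contained in $Z'$.

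On the symplectic side, the full turns at the punctures give $m$ even central elements of $\End(A)$. Their pairwise products vanish, and each has linearly independent powers. The $\K[t]$-torsion in $\End(A)$ is a finite dimensional ideal, so these elements remain nonzero over $\K(t)$. Hence there are at least $m$ simple factors, and $Z'$ contains every leg of $Z$.

\emph{Step 4.} Since $Z$ is connected and $Z'$ is nonempty, Steps 2 and 3 give $Z'=Z$. So $E''$ is always zero, and $\cF$ contains all objects with proper support. The quotient by these objects is, up to summands, the product of the categories at the generic points of the legs. The object $A$ split-generates this product, since it is nonzero in each factor.
\end{proof}

\section{HMS for orbifold spheres in dimension three}\label{s:three}

We now prove Theorem \ref{th:sphere}. By Theorem \ref{th:B} and Remark \ref{rm:scale}, it suffices to compare $(X,W)$ with a toric model carrying the potential
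$$W^{tor}=W_0+u^{a_1}+\sum_bU_b^{a_b}+Qv^{a_n}.$$
If $a_2=\dots=a_{n-1}=a$, we use a single block, and the substitution $U=y$, $V=x-y^{a-1}$ identifies the two models. Otherwise $n\ge4$, and our numbering gives $a_n\ge a_1\ge3$. We assume this from now on, take the blocks to be singletons, and compare the models chart by chart.

On $\bA^3$ put $w_j=u_jv_jy+y^{a_j}$, with the term $u_2^{a_1}$ added if $j=2$, and the term $Qv_{n-1}^{a_n}$ added if $j=n-1$.

\begin{lemma}\label{l:charts}
On the $j$-th chart of either $(X,W)$ or $(X^{tor},W^{tor})$, the singular locus of the zero fiber is the critical locus of $w_j$. Moreover, the category $MF^\pi$ of this chart is equivalent to $MF^\pi(\bA^3,w_j)$, by an equivalence which preserves supports.
\end{lemma}

\begin{proof}
For $X^{tor}$ the first claim is Lemma \ref{l:nil}. Consider a singular point of $W^{-1}(0)\subset X$. If $a_n<\infty$, apply to the equation $W=0$ a derivation of $\K$ which sends $Q$ to $1$. Since $dW=0$ at the point, this gives $v=0$. If $a_1<\infty$, the vector field $u_j\partial_{u_j}-v_j\partial_{v_j}$ then gives $u=0$. So the singular points are the critical points of $xy=u_jv_jy+y^{a_j}$ at which $u^{a_1}$ and $v^{a_n}$ vanish. These are the critical points of $w_j$.

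We use the following form of Tougeron's lemma \cite{To}. Let $w$ be a polynomial with Jacobian ideal $J$, and let $\fr=\sqrt J$. If $w'-w\in\fr J^2$, then an automorphism of the $\fr$-adic completion, equal to the identity modulo $\fr^2$, takes $w$ to $w'$. To see this, let $\mathbf g$ be the gradient of $w$, and write $w'-w=\mathbf g^TB\mathbf g$, where $B$ has entries in $\fr$. Taylor's formula gives
$$w(z+M\mathbf g)=w(z)+\mathbf g^T\bigl(M+M^TH(M)M\bigr)\mathbf g$$
for a polynomial matrix $H(M)$. The equation $M=B-M^TH(M)M$ can be solved by iteration. It thus suffices to compare potentials modulo $\fr J^2$.

On the $j$-th chart of $X^{tor}$, take
$$w=w_j(u_j,v_j,U_j)+\sum_{i\ne j}U_i\bigl(V_i+U_i^{a_i-1}\bigr).$$
Its Jacobian ideal contains $U_i$ and $V_i$ for $i\ne j$. By \eqref{eq:uv}, $W^{tor}-w\in J^3$. Kn\"orrer periodicity then removes the sum.

On the $j$-th chart of $X$, take $w=w_j$. The difference $W-w$ consists of $u^{a_1}$ if $j>2$, and of $Qv^{a_n}$ if $j<n-1$. By symmetry it suffices to show that $v^3\in\fr J^2$ for $j<n-1$. Each $V_i$ lies in the ideal $(y,u_jv_j)$, and $u_jv_j\equiv\partial_yw$ modulo $y$. So \eqref{eq:uv} gives $v\in J+(v_jy)$. If $j>2$ or $a_1=\infty$, then $v_jy=\partial_{u_j}w$, and $v^3\in J^3$.

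There remains the case $w=uv_2y+y^a+u^b$, where $u=u_2$, and $a=a_2\ge2$ and $b=a_1\ge3$ are finite. Here $uy=\partial_{v_2}w$ and
$$bu^b=u\,\partial_uw-uv_2y,\qquad ay^a=y\,\partial_yw-uv_2y$$
all lie in $J$, so $u,y\in\fr$. Also $v\in J+(u^{b-1})$. Since $2b-2\ge b+1$ and $3b-3\ge2b$, we get $v^3\in\fr J^2+(u^{2b})$. Finally, modulo $\fr J^2$,
$$b^2u^{2b}\equiv(uv_2y)^2=uy\,(\partial_yw-ay^{a-1})(\partial_uw-bu^{b-1})\equiv ab\,(uy)^2y^{a-2}u^{b-2}\equiv0,$$
as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:sphere}]
Each of $MF^\pi(X,W)$ and $MF^\pi(X^{tor},W^{tor})$ is the homotopy limit of a diagram
$$\cB_2\to\cB_{2,3}\leftarrow\cB_3\to\dots\leftarrow\cB_{n-1},$$
formed by the categories of the charts and of their consecutive overlaps. Up to summands, $\cB_{j,j+1}$ is the quotient of either neighbor by the objects whose support misses the overlap. It is the category of $\Z/2$-graded perfect complexes over $\K[z^{\pm1}]$, because $w_j$ is Morse-Bott along the punctured $v_j$-axis, with split Hessian.

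Lemma \ref{l:charts} identifies the categories $\cB_j$ of the two diagrams. It therefore gives two identifications of their categories $\cB_{j,j+1}$, which differ by an autoequivalence preserving supports. Such an autoequivalence is a shift. Indeed, after a shift it fixes $\cO$, since $\K[z^{\pm1}]$ is a principal ideal domain. The induced automorphism of $\K[z^{\pm1}]$ fixes every point, so it is the identity. The higher terms of the functor can be removed, because $HH^{k}(\K[z^{\pm1}])=0$ for $k\ge2$.

We shift the identifications of $\cB_3,\dots,\cB_{n-1}$ in turn so as to cancel these shifts. The two diagrams are then equivalent, and so are their limits.
\end{proof}

\begin{remark}\label{rm:recover}
If all the orders are infinite, the model $X(n)$ of \cite{AAEKO} is also a chain of $n-2$ copies of $(\bA^3,uvy)$. It is obtained from Section \ref{ss:threefold} by exchanging $x$ and $y$ on every second chart. The last proof shows that it has the same category as our $(X,W)$. In this case idempotent completion has no effect, by \cite[Appendix B]{AAEKO}.
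\end{remark}

\appendix
\section{A generation result for graded curves}

Here $\cC$ is closed. Good curves were defined in Section \ref{s:fukaya}.

\begin{prop}\label{p:curves}
One can choose $\Sigma$, and a finite $G$-invariant collection of good simple closed curves in $\Sigma^\circ$, with the following properties.
\begin{itemize}
\item[(1)] Equipped with rank one local systems, the curves generate the torsion in the wrapped category of $\Sigma^\circ$.
\item[(2)] They split-generate $\cF(\cC)$.
\item[(3)] For each $p\in D$, the collection contains curves $\gamma,\gamma'$ which meet in two points and bound two bigons of equal area. Each bigon contains one point of $D$, and one of these points is $p$. Moreover, an embedded arc from $p$ to another point of $Gp$ crosses $\gamma$ once and misses $\gamma'$.
\end{itemize}
\end{prop}

Let $\tilde D\subset\bH$ be the preimage of the cone points. For $c\in\Gamma$ of infinite order, let $A_c$ be the annulus $\bH/\langle c\rangle$.

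\begin{lemma}\label{l:good}
Let $\gamma_0\subset A_c$ be an essential simple closed curve avoiding the image of $\tilde D$. For some $N\ge1$, its preimage in $A_{c^N}$ is isotopic in that annulus to a good simple closed curve. If the preimage crosses a given embedded arc between two points of $\tilde D$ exactly once, the isotopy can be supported away from this arc.
\end{lemma}

\begin{proof}
The Maslov number of $\gamma_0$ is rational, so for suitable $N$ that of its preimage lies in $\delta\Z$. Pushing a curve across a point of $\tilde D$ changes its Maslov number by $\pm\delta$, with the sign determined by the side on which the point lies. Each side contains infinitely many such points, so finger moves make the Maslov number zero. Each side also has infinite area, so a further isotopy in the complement of $\tilde D$ makes the curve exact. Removing the given arc leaves each side connected, so all these moves can avoid it.
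\end{proof}

\begin{proof}[Proof of Proposition \ref{p:curves}]
Choose arcs which cut $C$ into discs, each of which either has distinct endpoints or is nonseparating. A lift $\ell$ of such an arc to $\bH$ has distinct endpoints, so it embeds in some $A_c$. Choose an essential simple closed curve in $A_c$ which crosses $\ell$ once. By Lemma \ref{l:good}, after replacing $c$ by a power, we may take it to be a good curve $\gamma_\ell$.

Next let $\Sigma_1$ be any smooth finite Galois cover of $\cC$, and take a split-generating $A_{2h}$-chain $(\beta_i)$ in it. By Lemma \ref{l:good}, a multiple cover of each $\beta_i$ is regularly homotopic, through unobstructed curves, to a good curve $\gamma_i$. The $\beta_i$ form a basis of $H_1(\Sigma_1)$. After moving the chain by a symplectic isotopy with suitable flux, we may therefore assume that all these homotopies sweep zero area. Then $\beta_i$ is a summand of $\gamma_i$, so the $\gamma_i$ split-generate $\cF(\cC)$.

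By Scott's theorem \cite{Sc}, any compact subset of $A_c$ embeds in an intermediate finite cover of $\cC$. Apply this to large compact subannuli containing the finitely many curves and arcs above, and let $\Sigma$ be a smooth Galois cover dominating the resulting covers. Then all components of the preimages of the $\gamma_\ell$ and $\gamma_i$ in $\Sigma$ are good simple closed curves. Each lift to $\Sigma$ of each of our arcs is crossed exactly once by one of them. We may also assume that each side of such a curve contains at least three preimages of every cone point. We put all these curves in our collection. This gives (2).

Now let $\ell\subset\Sigma$ be a lift of one of the arcs, with endpoints $p,p'$, and let $\gamma$ cross it once. Isotope $\gamma$ so that it runs along $\ell$, passing $p$ on one side and $p'$ on the other. The rest of $\gamma$ determines a second arc $\ell'$ from $p'$ to $p$. Let $\gamma'$ be the curve which follows $\ell\cup\ell'$, but passes each of $p$ and $p'$ on the opposite side from $\gamma$. The two changes in the Maslov number cancel. We can place $\gamma'$ so that it meets $\gamma$ in two points, and so that the two bigons, containing $p$ and $p'$ respectively, have equal area. Then $\gamma'$ is good, by \eqref{eq:area}. We add these curves to the collection, $G$-equivariantly. An arc which leaves $p$ across $\gamma$ can be continued to another point of $Gp$ without meeting $\gamma\cup\gamma'$ again. Every point of $D$ is an endpoint of some $\ell$, so this proves (3).

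Finally, let $\sigma,\sigma':\ell\to\ell'$ and $\bar\sigma,\bar\sigma':\ell'\to\ell$ be the shortest chords at $p$ and $p'$. Taking cones of chords corresponds to joining arcs along them \cite{HKK}. So the cones of $\sigma+\sigma'$ and $\bar\sigma+\bar\sigma'$ are $\gamma$ and $\gamma'$, in some order, equipped with rank one local systems. These morphisms are homogeneous because the curves have Maslov number zero. With suitable signs, their composite is $x_p+x_{p'}$, which is the action of $F_{\Sigma^\circ}$ on $\ell$. By the octahedral axiom, its cone is generated by $\gamma$ and $\gamma'$. The arcs $\ell$ generate $\W(\Sigma^\circ)$, and (1) follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AAEKO} M.~Abouzaid, D.~Auroux, A.~I.~Efimov, L.~Katzarkov, D.~Orlov, \emph{Homological mirror symmetry for punctured spheres}, J. Amer. Math. Soc. 26 (2013).

\bibitem{AJL} L.~Alonso Tarr\'io, A.~Jerem\'ias L\'opez, J.~Lipman, \emph{Duality and flat base change on formal schemes}, Contemp. Math. 244 (1999).

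\bibitem{AS} D.~Auroux, I.~Smith, \emph{Fukaya categories of surfaces, spherical objects, and mapping class groups}, Forum Math. Sigma 9 (2021).

\bibitem{BSW1} S.~Barmeier, S.~Schroll, Z.~Wang, \emph{Partially wrapped Fukaya categories of orbifold surfaces}, arXiv:2407.16358.

\bibitem{BSW2} S.~Barmeier, S.~Schroll, Z.~Wang, \emph{Deformations of partially wrapped Fukaya categories of surfaces}, arXiv:2512.16354.

\bibitem{Bo} R.~Bocklandt, \emph{Noncommutative mirror symmetry for punctured surfaces}, with an appendix by M.~Abouzaid, Trans. Amer. Math. Soc. 368 (2016).

\bibitem{BK1} R.~Bocklandt, J.~van de Kreeke, \emph{Deformations of gentle $A_\infty$-algebras}, arXiv:2304.10223.

\bibitem{BK2} R.~Bocklandt, J.~van de Kreeke, \emph{Deformed mirror symmetry for punctured surfaces}, arXiv:2305.12608.

\bibitem{CDGG} B.~Chantraine, G.~Dimitroglou Rizell, P.~Ghiggini, R.~Golovko, \emph{Geometric generation of the wrapped Fukaya category of Weinstein manifolds and sectors}, Ann. Sci. \'Ec. Norm. Sup\'er. 57 (2024).

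\bibitem{CCJ} C.-H.~Cho, D.~Choa, W.~Jeong, \emph{Berglund-H\"ubsch mirrors of invertible curve singularities via Floer theory}, preprint.

\bibitem{CHL1} C.-H.~Cho, H.~Hong, S.-C.~Lau, \emph{Localized mirror functor for Lagrangian immersions, and homological mirror symmetry for $\mathbb P^1_{a,b,c}$}, J. Differential Geom. 106 (2017).

\bibitem{CHL2} C.-H.~Cho, H.~Hong, S.-C.~Lau, \emph{Noncommutative homological mirror functor}, Mem. Amer. Math. Soc. 271 (2021).

\bibitem{Dy} T.~Dyckerhoff, \emph{Compact generators in categories of matrix factorizations}, Duke Math. J. 159 (2011).

\bibitem{Ef} A.~I.~Efimov, \emph{Homological mirror symmetry for curves of higher genus}, Adv. Math. 230 (2012).

\bibitem{GS} B.~Gammage, V.~Shende, \emph{Mirror symmetry for very affine hypersurfaces}, Acta Math. 229 (2022).

\bibitem{Ga1} S.~Ganatra, \emph{Symplectic cohomology and duality for the wrapped Fukaya category}, arXiv:1304.7312.

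\bibitem{Ga2} S.~Ganatra, \emph{Automatically generating Fukaya categories and computing quantum cohomology}, arXiv:1605.07702.

\bibitem{GPS} S.~Ganatra, J.~Pardon, V.~Shende, \emph{Sectorial descent for wrapped Fukaya categories}, J. Amer. Math. Soc. 37 (2024).

\bibitem{HKK} F.~Haiden, L.~Katzarkov, M.~Kontsevich, \emph{Flat surfaces and stability structures}, Publ. Math. IH\'ES 126 (2017).

\bibitem{Hi} Y.~Hirano, \emph{Derived Kn\"orrer periodicity and Orlov's theorem for gauged Landau-Ginzburg models}, Compos. Math. 153 (2017).

\bibitem{Is} M.~U.~Isik, \emph{Equivalence of the derived category of a variety with a singularity category}, Int. Math. Res. Not. (2013).

\bibitem{Lee} H.~Lee, \emph{Homological mirror symmetry for open Riemann surfaces from pair-of-pants decompositions}, arXiv:1608.04473.

\bibitem{LP1} Y.~Lekili, A.~Polishchuk, \emph{Auslander orders over nodal stacky curves and partially wrapped Fukaya categories}, J. Topol. 11 (2018).

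\bibitem{LP2} Y.~Lekili, A.~Polishchuk, \emph{Homological mirror symmetry for the symmetric squares of punctured spheres}, arXiv:2105.03936.

\bibitem{LV} W.~Lowen, M.~Van den Bergh, \emph{The curvature problem for formal and infinitesimal deformations}, arXiv:1505.03698.

\bibitem{Or1} D.~Orlov, \emph{Matrix factorizations for nonaffine LG-models}, Math. Ann. 353 (2012).

\bibitem{Or2} D.~Orlov, \emph{Formal completions and idempotent completions of triangulated categories of singularities}, Adv. Math. 226 (2011).

\bibitem{PS1} J.~Pascaleff, N.~Sibilla, \emph{Topological Fukaya category and mirror symmetry for punctured surfaces}, Compos. Math. 155 (2019).

\bibitem{PS2} J.~Pascaleff, N.~Sibilla, \emph{Fukaya categories of higher-genus surfaces and pants decompositions}, arXiv:2103.03366.

\bibitem{Pr} A.~Preygel, \emph{Thom-Sebastiani and duality for matrix factorizations}, arXiv:1101.5834.

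\bibitem{Sc} P.~Scott, \emph{Subgroups of surface groups are almost geometric}, J. London Math. Soc. 17 (1978); correction, 32 (1985).

\bibitem{Se1} P.~Seidel, \emph{Fukaya categories and deformations}, Proc. ICM (Beijing, 2002), Vol. II.

\bibitem{Se2} P.~Seidel, \emph{Homological mirror symmetry for the genus two curve}, J. Algebraic Geom. 20 (2011).

\bibitem{Sh} N.~Sheridan, \emph{Homological mirror symmetry for Calabi-Yau hypersurfaces in projective space}, Invent. Math. 199 (2015).

\bibitem{To} J.-C.~Tougeron, \emph{Id\'eaux de fonctions diff\'erentiables I}, Ann. Inst. Fourier 18 (1968).

\end{thebibliography}

\end{document}
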